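\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\dxt}{\,dx\,dt}
\newcommand{\be}{\mathbf{e}}
\newcommand{\oy}{\overline{y}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\curl}{\operatorname{curl}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{Local exact controllability to the trajectories of the $N$-dimensional Navier--Stokes system with one scalar control in an arbitrary control domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
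We prove that the Navier--Stokes system with no-slip boundary condition, in dimension two or three, is locally exactly controllable to the trajectories by a force which has one prescribed direction and acts in an arbitrary open set. In time $T$, every initial state within distance $e^{-C/T}$ of the trajectory can be controlled. For the null trajectory the cost is at most $e^{C/T}\|y^0\|^{1/2}$, and in dimension three the exponent $1/2$ cannot be improved in general.
\end{abstract}

{\bf Subject Classification:} 35Q30, 93B05, 93B07, 93C10

\medskip
{\bf Keywords:} Navier--Stokes system, controllability to the trajectories, Carleman inequalities, Reynolds stress, cost of fast controls

\section{Introduction}

Throughout the paper, $\Om\subset\R^N$ ($N=2$ or $3$) is a bounded connected open set with $C^\infty$ boundary, $\om$ is any nonempty open subset of $\Om$, and $\be\in\R^N$ is any unit vector. For $T>0$ we write $Q=\Om\times(0,T)$ and $\Sigma=\partial\Om\times(0,T)$. We study the system
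\begin{equation}\label{eq:NS}
\left\{\begin{array}{ll}
y_t-\Delta y+(y\cdot\nabla)y+\nabla p=f+v\,\mathbf 1_\om\,\be&\mbox{ in }Q,\\
\nabla\cdot y=0&\mbox{ in }Q,\\
y=0&\mbox{ on }\Sigma,\\
y(0)=y^0&\mbox{ in }\Om,
\end{array}\right.
\end{equation}
in which $f$ is a given square integrable force and the control $v$ is a \emph{scalar} function.

A trajectory is a solution $\oy$ of \eqref{eq:NS} with $v=0$. Our aim is to show that, if $y^0$ is close to $\oy(0)$, some control $v$ achieves
$$y(T)=\oy(T)\ \mbox{ in }\Om,$$
and to estimate both the admissible distance and the size of $v$.

With $N$ scalar controls, this property is due to Imanuvilov \cite{Ima} and to Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP1}. In \cite{FGIP2} the number of controls was lowered to $N-1$, under a geometric condition which requires $\om$ to touch $\partial\Om$. For an arbitrary $\om$, the results with fewer than $N$ controls that we know of concern the target $\oy=0$. Coron and Guerrero \cite{CorGue} treated the Stokes system with $N-1$ controls, and Carre\~no and Guerrero \cite{CarGue} the Navier--Stokes system with $N-1$ controls. Coron and Lissy \cite{CorLis} then obtained local null controllability with one control for $N=3$, by the return method and a computer-assisted algebraic argument. In that situation the linearized system may fail to be approximately controllable, as shown by Lions and Zuazua \cite{LioZua}.

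As for the cost in small time, the bound $e^{C/T}$ was proved for the Stokes system by Chaves-Silva and Lebeau \cite{ChaLeb} with $N$ controls, and by Chaves-Silva, Ferreira-Silva and Souza \cite{CFS} with $N-1$ controls. The latter paper leaves as an open problem whether a bound of this order holds for the three-dimensional Navier--Stokes system with one control.

We use the spaces
$$V=\{y\in H^1_0(\Om)^N:\ \nabla\cdot y=0\},\qquad H=\mbox{the closure of $V$ in }L^2(\Om)^N,$$
with $\|y\|_V=\|\nabla y\|_{L^2(\Om)}$. Strong solutions on $(a,b)$ are those which belong to
$$X(a,b)=L^2(a,b;H^2(\Om)^N\cap V)\cap H^1(a,b;H)\subset C([a,b];V),$$
and we set $\|y\|_{X(a,b)}=\|y\|_{L^2(a,b;H^2)}+\|y_t\|_{L^2(a,b;L^2)}+\|y\|_{L^\infty(a,b;V)}$. The trajectory is given on an interval $(0,T_0)$ and satisfies
\begin{equation}\label{eq:hyp}
\oy\in X(0,T_0)\cap L^\infty(0,T_0;W^{1,\infty}(\Om)^N),\qquad \oy\in C^\infty(\om\times[0,T_0])^N.
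\end{equation}

\begin{Theorem}\label{teo:main}
Let $\oy$ be a trajectory satisfying \eqref{eq:hyp}, let $k\geq0$ be an integer and let $0<\theta<1/2$. There exists $C>0$ with the following property. For every $0<T\leq\min\{1,T_0\}$ and every $y^0\in V$ such that
$$\|y^0-\oy(0)\|_V\leq e^{-C/T},$$
there is a scalar control $v\in C^k(\overline Q)$, with compact support in $\om\times[0,T]$, for which \eqref{eq:NS} has a strong solution $y$ satisfying $y(T)=\oy(T)$ and
\begin{equation}\label{eq:cost}
\|v\|_{C^k(\overline Q)}+\|y-\oy\|_{X(0,T)}\leq e^{C/T}\,\|y^0-\oy(0)\|_V^{\theta}.
\end{equation}
If $\oy=0$, the same statement holds with $\theta=1/2$.
\end{Theorem}

For $T>1$ it suffices to switch the control off at time $1$. When $f=0$, parabolic smoothing allows us to drop \eqref{eq:hyp} and to measure the initial distance in $L^2$.

\begin{Corollary}\label{cor:weak}
Let $f=0$, $T>0$, and let $\oy\in L^\infty(Q)^N$ be a Leray--Hopf solution of \eqref{eq:NS} with $v=0$. There exists $\delta>0$ such that, for every $y^0\in H$ with $\|y^0-\oy(0)\|_{L^2(\Om)}\leq\delta$, there are a scalar control $v\in C(\overline Q)$ and a weak solution $y\in L^\infty(0,T;H)\cap L^2(0,T;V)$ of \eqref{eq:NS} with $y(T)=\oy(T)$.
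\end{Corollary}

The last assertion of Theorem \ref{teo:main} gives an upper bound of the order asked for in \cite{CFS}. This bound is not linear in $y^0$, and in general it cannot be.

\begin{Proposition}\label{prop:sharp}
Let $\Om$ be the unit ball of $\R^3$, $f=0$ and $T>0$. There exist $\phi\in V$ and $c>0$ such that, for all small $\delta>0$, every control $v$ that drives a strong solution of \eqref{eq:NS} from $y^0=\delta\phi$ to $y(T)=0$ satisfies $\|v\|_{L^2(\om\times(0,T))}\geq c\,\delta^{1/2}$.
\end{Proposition}

\begin{Remark}
Taking $\oy=0$ and a coordinate vector for $\be$, we recover the main theorems of \cite{CarGue} and \cite{CorLis}. Our proof uses neither of them. We do not claim that the rate $1/T$ is optimal, and we do not know whether \eqref{eq:cost} holds with $\theta=1/2$ for every trajectory.
\end{Remark}

The proof rests on the equation for the difference $z=y-\oy$:
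\begin{equation}\label{eq:z}
Lz+\nabla\cdot(z\otimes z)+\nabla q=v\,\mathbf 1_\om\,\be,\qquad Lz:=z_t-\Delta z+(\oy\cdot\nabla)z+(z\cdot\nabla)\oy.
\end{equation}
We first control the linear part of \eqref{eq:z}, at cost $e^{C/T}$, by a fictitious force $\nabla\cdot S$, where $S$ is a symmetric matrix field supported in $\om$. This requires a Carleman estimate in which only the symmetric gradient of the adjoint state is observed. Next, a rapidly oscillating force parallel to $\be$ is used to create a velocity $w$, supported in $\om$, such that $w\otimes w$ is weakly close to $-S$ up to a multiple of the identity. The nonlinear term then acts as the fictitious force and reduces $\|z\|_V$ by a large factor. Repeating this on a sequence of shrinking time intervals, we reach $z(T)=0$.

Several ideas come from earlier work. Fictitious controls in the range of a differential operator are used in \cite{CorLis}. Producing a prescribed stress by superposing waves is the basic step of convex integration, as developed for fluids by De Lellis and Sz\'ekelyhidi \cite{DLS} after Nash. In control theory, Agrachev and Sarychev \cite{AgrSar} obtain missing directions from fast oscillations and the quadratic term. Iterations on shrinking intervals appear in \cite{LebRob} and \cite{LTT}; see the survey \cite{Mar}. The sources of the Carleman estimate are indicated after its statement.

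Section 2 contains the Carleman estimate. Section 3 deals with the linear system: we construct there the stress $S$ and the oscillating velocity $w$. Theorem \ref{teo:main} is proved in Section 4, followed by Corollary \ref{cor:weak} and Proposition \ref{prop:sharp}.

\section{Some preliminary results}

We fix two concentric open balls $\om_0\Subset\om_1\Subset\om$ and assume $0<T\leq\min\{1,T_0\}$. The letter $C$ and the symbol $O(\cdot)$ refer to constants which may depend on $\Om$, $\om_0$, $\om_1$, $\be$, on the integers $k$ and $m$ when these are present, and on upper bounds for $\|\oy\|_{L^\infty(0,T_0;W^{1,\infty})}$ and for finitely many derivatives of $\oy$ on $\overline{\om_1}\times[0,T_0]$. They never depend on $T$ or on the parameters $s,\mu,\eps$ below. Hence every statement made on $(0,T)$ holds, after a translation in time and with the same constants, on any subinterval of $(0,T_0)$ of length $T$.

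We begin with the weights. By \cite{FurIma} (see also \cite[Chapter 2]{Cor}), there is $\eta\in C^\infty(\overline\Om)$ which is positive in $\Om$, vanishes on $\partial\Om$ and has no critical point in $\overline\Om\setminus\om_0$. Put
$$\psi=e^{\gamma\eta}-1,\qquad \beta=c_\eta\gamma e^{\gamma\eta},\qquad c_\eta=1+\max_{\overline\Om}|\nabla^2\eta|.$$
Since $\nabla^2\psi=\gamma e^{\gamma\eta}(\gamma\nabla\eta\otimes\nabla\eta+\nabla^2\eta)$, we have
$$\nabla^2\psi(\nabla\psi,\nabla\psi)-\beta|\nabla\psi|^2\geq\gamma e^{\gamma\eta}(\gamma|\nabla\eta|^2-2c_\eta)|\nabla\psi|^2,$$
and we can fix $\gamma\geq1$ once and for all so that
\begin{equation}\label{eq:psi}
\begin{aligned}
&\nabla^2\psi+\beta\,\Id\geq\Id&&\mbox{in }\overline\Om,\\
&|\nabla\psi|\geq1,\quad \nabla^2\psi(\nabla\psi,\nabla\psi)-\beta|\nabla\psi|^2\geq1&&\mbox{in }\overline\Om\setminus\om_0.
\end{aligned}
\end{equation}
With $K=1+\max\psi$ and $s\geq1$, we define
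\begin{equation}\label{eq:weights}
\tau(t)=\frac st+\frac s{T-t},\qquad E=e^{-\tau\psi/4},\qquad \Phi=\tau(\psi-K)+E.
\end{equation}
These functions satisfy
\begin{equation}\label{eq:tau}
\tau\geq4s,\qquad|\tau'|\leq\frac{\tau^2}s,\qquad|\tau''|\leq\frac{2\tau^3}{s^2},\qquad \Phi\leq1-\tau,\qquad Ee^{2\Phi}\geq e^{-2K\tau}.
\end{equation}
Without the term $E$, this is the weight of \cite{FurIma}. The term $E$ is bounded, but it makes $\Phi$ much more convex in a boundary layer of width $1/\tau$.

Writing $D\vp=\nabla\vp+(\nabla\vp)^{\mathsf T}$, the adjoint system associated with $L$ is
\begin{equation}\label{eq:adj}
\left\{\begin{array}{ll}
-\vp_t-\Delta\vp-(D\vp)\oy+\nabla\pi=0&\mbox{ in }Q,\\
\nabla\cdot\vp=0&\mbox{ in }Q,\\
\vp=0&\mbox{ on }\Sigma.
\end{array}\right.
\end{equation}
The goal of this section is the following inequality.

\begin{Proposition}\label{prop:Carleman}
There exist $s_0\geq1$ and $C>0$, independent of $T$, such that for all $s\geq s_0$ every solution $\vp\in X(0,T)$ of \eqref{eq:adj} satisfies
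\begin{equation}\label{eq:Carleman}
\iint_Q\tau^4e^{-2K\tau}|\nabla\vp|^2\dxt\leq C\int_0^T\!\!\int_{\om_0}|D\vp|^2\dxt.
\end{equation}
\end{Proposition}

As in \cite{Gue,CorGue,CarGue}, we eliminate the pressure by differentiating the equation, and we make up for the lost boundary conditions by regularity estimates. A spectral form of this idea is used in \cite{ChaLeb}. In \cite{Gue,CorGue,CarGue} the weights blow up like a high power of $1/t$. The term $E$ allows us to keep the first power, which leads to the cost $e^{C/T}$.

We need three lemmas. The first one is a Carleman inequality for $P_\nu=\nu\partial_t+\Delta$, with $\nu\in\{0,1\}$. It differs from the classical one by the first term of
$$I(g):=\iint_Q\tau^4e^{-2K\tau}|g|^2\dxt+\iint_Qe^{2\Phi}\big(\tau^3|g|^2+\tau|\nabla g|^2\big)\dxt.$$

\begin{Lemma}\label{lem:heat}
Let $\nu\in\{0,1\}$ and $s\geq C$. If $g$ vanishes on $\{\tau\psi\leq1\}$ and $\tau^{-2}(|g|+|\nabla g|+|P_\nu g|)\in L^2(Q)$, then
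\begin{equation}\label{eq:heat}
I(g)\leq C\iint_Qe^{2\Phi}|P_\nu g|^2\dxt+C\int_0^T\!\!\int_{\om_0}\tau^3e^{2\Phi}|g|^2\dxt.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\chi_1$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The function $\chi_1(\tau/j)g$ has compact support in $Q$. Since $e^\Phi\leq e^{1-\tau}$ and $|\partial_t\chi_1(\tau/j)|\leq C\tau^2/j$, both sides of \eqref{eq:heat} for this function converge to those for $g$ as $j\to\infty$. After mollification, we may therefore assume that $g\in C_c^\infty(Q)$.

Set $u=e^\Phi g$. Then $e^\Phi P_\nu g=M_1u+M_2u$, where
$$M_1u=\Delta u+(|\nabla\Phi|^2-\nu\Phi_t)u,\qquad M_2u=\nu u_t-2\nabla\Phi\cdot\nabla u-(\Delta\Phi)u.$$
For any smooth function $b$, integration by parts in $L^2(Q)$ gives
\begin{align*}
2(M_1u,M_2u)&=\iint_Q4\nabla^2\Phi(\nabla u,\nabla u)\\
&\quad+\iint_Q\big[4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi-4\nu\nabla\Phi\cdot\nabla\Phi_t+\nu^2\Phi_{tt}\big]u^2,\\
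-(M_1u,bu)&=\iint_Qb|\nabla u|^2-\iint_Q\big[\tfrac12\Delta b+b(|\nabla\Phi|^2-\nu\Phi_t)\big]u^2.
\end{align*}
Moreover, because $\|M_1u+\frac12bu\|^2\geq0$,
\begin{equation}\label{eq:square}
\|e^\Phi P_\nu g\|^2\geq2(M_1u,M_2u)-(M_1u,bu)-\tfrac14\|bu\|^2.
\end{equation}

Let $\sigma=\tau(1-E/4)\in[3\tau/4,\tau]$ and choose $b=4\beta\sigma$. We compute
\begin{gather*}
\nabla\Phi=\sigma\nabla\psi,\qquad \nabla^2\Phi=\sigma\nabla^2\psi+\tfrac1{16}\tau^2E\,\nabla\psi\otimes\nabla\psi,\\
\Delta^2\Phi=\tfrac1{256}\tau^4E|\nabla\psi|^4+O(\tau+\tau^3E),\qquad \Delta b=O(\tau+\tau^3E).
\end{gather*}
By \eqref{eq:tau} and the boundedness of $\tau\psi E$ and $(\tau\psi)^2E$, we also have $|\Phi_t|+|\nabla\Phi_t|\leq C\tau^2/s$ and $|\Phi_{tt}|\leq C\tau^3/s^2$. Thus the right-hand side of \eqref{eq:square} equals
$$\iint_Q\Big[4\sigma(\nabla^2\psi+\beta\,\Id)(\nabla u,\nabla u)+\tfrac14\tau^2E(\nabla\psi\cdot\nabla u)^2+\Theta u^2\Big]\dxt,$$
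where
$$\Theta=4\sigma^3\big(\nabla^2\psi(\nabla\psi,\nabla\psi)-\beta|\nabla\psi|^2\big)+\Big(\frac{\tau^2\sigma^2}4-\frac{\tau^4}{256}\Big)E|\nabla\psi|^4+O\Big(\frac{\tau^3}s+\tau^3E\Big).$$
Note that $4\sigma^3\geq\tau^3$ and $\tau^2\sigma^2/4-\tau^4/256\geq\tau^4/8$. By \eqref{eq:psi}, for large $s$ we have $\Theta\geq\frac1{16}(\tau^3+\tau^4E)$ when $x\notin\om_0$. On $\om_0$ the function $\psi$ is bounded below by a positive constant, so that $\tau E\leq C$ and $|\Theta|\leq C\tau^3$ there. Using the first line of \eqref{eq:psi} for the gradient term, we obtain
$$\iint_Q\big[\tau|\nabla u|^2+(\tau^3+\tau^4E)u^2\big]\dxt\leq C\|e^\Phi P_\nu g\|^2+C\int_0^T\!\!\int_{\om_0}\tau^3u^2\dxt.$$
Since $e^\Phi|\nabla g|\leq|\nabla u|+C\tau|u|$ and $Eu^2\geq e^{-2K\tau}g^2$, this gives \eqref{eq:heat}.
\end{proof}

The second lemma bounds the mass of a function in a boundary layer.

\begin{Lemma}\label{lem:layer}
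If $0<d\leq\min_{\overline{\om_0}}\psi$ and $g\in H^1(\Om)$, then
$$\int_{\{\psi<d\}}g^2\,dx\leq Cd\,\|g\|_{L^2(\Om)}\|g\|_{H^1(\Om)}.$$
\end{Lemma}

\begin{proof}
The function $\psi_d=\min\{\psi,d\}$ vanishes on $\partial\Om$, and $|\nabla\psi|\geq1$ on $\{\psi<d\}$. Hence the integral is at most
$\int_\Om g^2\,\nabla\psi\cdot\nabla\psi_d\,dx=-\int_\Om\psi_d\,\nabla\cdot(g^2\nabla\psi)\,dx$, and $0\leq\psi_d\leq d$.
\end{proof}

The last lemma collects standard estimates for the system
\begin{equation}\label{eq:lin}
\left\{\begin{array}{ll}
Lz+\nabla q=G,\quad\nabla\cdot z=0&\mbox{ in }Q,\\
z=0&\mbox{ on }\Sigma,\\
z(0)=z^0&\mbox{ in }\Om.
\end{array}\right.
\end{equation}
Let $\mathcal A$ be the Stokes operator, for which $\|z\|_{H^2}\leq C\|\mathcal Az\|_{L^2}$. The estimates are obtained by multiplying the equation by $z$, $\mathcal Az$ and $t\mathcal Az$ and using Gronwall's lemma (see \cite{Tem}).

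\begin{Lemma}\label{lem:reg}
For $z^0\in V$ and $G\in L^2(Q)^N$, system \eqref{eq:lin} has a unique strong solution, and
$$\|z\|_{X(0,T)}\leq C\big(\|z^0\|_V+\|G\|_{L^2(Q)}\big).$$
If $G=0$, then $\|z(t)\|_{L^2}+t^{1/2}\|z\|_{X(t,T)}\leq C\|z^0\|_{L^2}$ for $0<t<T$. The same statements hold for \eqref{eq:adj}, with time reversed.
\end{Lemma}

\subsection{Proof of Proposition \ref{prop:Carleman}}

The proof has three steps.
\begin{itemize}
\item In Step 1 we subtract a rigid motion from $\vp$, so that all local terms can be bounded by $D\vp$.
\item In Step 2 we apply Lemma \ref{lem:heat} outside a boundary layer.
\item In Step 3 we absorb the contribution of that layer.
\end{itemize}

\textbf{Step 1.} Let $\zeta=\curl\vp$ be the matrix with entries $\zeta_{ij}=\partial_i\vp_j-\partial_j\vp_i$. Taking the curl of \eqref{eq:adj} and using $\nabla\cdot\vp=0$, we find
\begin{equation}\label{eq:vort}
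\begin{aligned}
-P_1\zeta_{ij}&=\oy\cdot\nabla\zeta_{ij}+\sum_l\big((D\vp)_{jl}\,\partial_i\oy_l-(D\vp)_{il}\,\partial_j\oy_l\big),\\
P_0\vp_j&=\sum_i\partial_i\zeta_{ij}.
\end{aligned}
\end{equation}
Fix $\varrho\in C_c^\infty(\om_0)$ with integral $1$. Define
$$\zeta^*(t)=\int_{\om_0}\varrho\,\zeta\,dx,\qquad R_j(x,t)=R_j^0(t)+\frac12\sum_i\zeta^*_{ij}(t)\,x_i,$$
where the vector $R^0(t)$ is chosen so that $\int\varrho\,(\vp-R)\,dx=0$. Then $DR=0$ and $\curl R=\zeta^*$. We set
$$\widetilde\vp=\vp-R,\qquad\widetilde\zeta=\zeta-\zeta^*=\curl\widetilde\vp,\qquad g=(\widetilde\vp,\widetilde\zeta).$$

The weighted means of $\widetilde\vp$ and $\curl\widetilde\vp$ vanish, and the only rigid motion with this property is $0$. Korn's inequality in the ball $\om_0$ therefore gives $\|\widetilde\vp\|_{H^1(\om_0)}\leq C\|D\vp\|_{L^2(\om_0)}$. Next, since $\Delta\vp=\nabla\cdot D\vp$, we have $\zeta_t=-\curl\big(\nabla\cdot D\vp+(D\vp)\oy\big)$. Testing this identity with $\varrho$ and moving the space derivatives onto $\varrho$, we bound $(\zeta^*)'$ by $D\vp$ on $\om_0$. Altogether, for almost every $t$,
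\begin{equation}\label{eq:local}
\|g(t)\|_{L^2(\om_0)}+|(\zeta^*)'(t)|\leq C\|D\vp(t)\|_{L^2(\om_0)}.
\end{equation}

Because $\vp(t)\in V$, we have $\int_\Om\zeta\,dx=0$ and $\|\zeta\|^2_{L^2(\Om)}=2\|\vp\|_V^2$. Hence $\|\widetilde\zeta\|^2_{L^2(\Om)}=2\|\vp\|_V^2+|\Om|\,|\zeta^*|^2$. This proves the first of the inequalities
\begin{equation}\label{eq:global}
\|\vp(t)\|_V\leq\|g(t)\|_{L^2(\Om)},\qquad\|g(t)\|_{H^1(\Om)}\leq C\|\vp(t)\|_{H^2(\Om)};
\end{equation}
the second follows from $|R^0|+|\zeta^*|\leq C\|\vp\|_V$. Finally, since $D\vp=D\widetilde\vp$ and $\nabla\zeta=\nabla\widetilde\zeta$, equations \eqref{eq:vort} imply
\begin{equation}\label{eq:diffineq}
|P_0\widetilde\vp|+|P_1\widetilde\zeta|\leq C\big(|\nabla g|+|(\zeta^*)'|\big)\quad\mbox{in }Q.
\end{equation}

\textbf{Step 2.} Let $W=\tau^2e^{-2K\tau}$ and $\mathcal B=\{(x,t)\in Q:\ \tau\psi<2\}$. We introduce the finite quantities
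\begin{gather*}
Z=\iint_Q\tau^2W|g|^2\dxt,\qquad Y=\int_0^TW\|\vp\|^2_{H^2(\Om)}\,dt,\\
\Lambda=\iint_{\mathcal B}W\big(\tau^2|g|^2+|\nabla g|^2\big)\dxt.
\end{gather*}
Let $\chi=1-\chi_1(\tau\psi)$, where $0\leq\chi_1\leq1$ is as in the proof of Lemma \ref{lem:heat}. Then $\chi=0$ on $\{\tau\psi\leq1\}$, $\chi=1$ outside $\mathcal B$, and
$$|\nabla\chi|\leq C\tau\mathbf 1_{\mathcal B},\qquad|\chi_t|+|\Delta\chi|\leq C\tau^2\mathbf 1_{\mathcal B}.$$
From \eqref{eq:diffineq} we deduce
$$|P_0(\chi\widetilde\vp)|+|P_1(\chi\widetilde\zeta)|\leq C\Big(|\nabla(\chi g)|+|(\zeta^*)'|+\big(\tau^2|g|+\tau|\nabla g|\big)\mathbf 1_{\mathcal B}\Big).$$
We apply Lemma \ref{lem:heat} with $\nu=0$ to the components of $\chi\widetilde\vp$, and with $\nu=1$ to those of $\chi\widetilde\zeta$. We have $e^{2\Phi}\leq Ce^{-2K\tau}$ in $\mathcal B$ and $\tau^3e^{2\Phi}\leq C$ in $Q$. Together with \eqref{eq:local}, this yields
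$$I(\chi g)\leq C\iint_Qe^{2\Phi}|\nabla(\chi g)|^2\dxt+C\Lambda+C\int_0^T\!\!\int_{\om_0}|D\vp|^2\dxt.$$
For large $s$ the first term on the right is absorbed by $I(\chi g)$. Since $Z\leq I(\chi g)+\Lambda$, we arrive at
\begin{equation}\label{eq:step2}
Z\leq C\Lambda+C\int_0^T\!\!\int_{\om_0}|D\vp|^2\dxt.
\end{equation}

\textbf{Step 3.} Multiplying \eqref{eq:adj} by $\mathcal A\vp$, we get
$$\frac d{dt}\|\vp\|_V^2=2\|\mathcal A\vp\|^2_{L^2}-2\big((D\vp)\oy,\mathcal A\vp\big)\geq\|\mathcal A\vp\|^2_{L^2}-C\|\vp\|_V^2.$$
We multiply by $W$, which tends to $0$ at $t=0$ and $t=T$, and integrate. By \eqref{eq:tau}, $W+|W'|\leq Cs^{-1}\tau^2W$. Hence \eqref{eq:global} gives
$$Y\leq C\int_0^T(W+|W'|)\|\vp\|_V^2\,dt\leq Cs^{-1}Z.$$
Lemma \ref{lem:layer} with $d=2/\tau(t)$, the second inequality in \eqref{eq:global} and the Cauchy--Schwarz inequality now show that
$$\Lambda\leq C\int_0^T\tau W\|g\|_{L^2(\Om)}\|g\|_{H^1(\Om)}\,dt+CY\leq C\big(\sqrt{ZY}+Y\big)\leq Cs^{-1/2}Z.$$
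For large $s$ the term $C\Lambda$ in \eqref{eq:step2} is absorbed by $Z$. By \eqref{eq:global}, $Z$ dominates the left-hand side of \eqref{eq:Carleman}, and the proposition follows.\qed

\section{Controllability of the linear system}

In this section we use the cylinders
$$Q_0=\om_0\times(T/4,T/2),\qquad Q_1=\om_1\times(T/8,5T/8).$$
Functions defined on them are extended by zero. Let $\mathbb S$ be the space of real symmetric $N\times N$ matrices. For $F\in L^2(Q_1;\mathbb S)$ we define the seminorm
$$\|F\|_*=\sup\Big\{\Big|\iint_{Q_1}F:\nabla\vp\dxt\Big|:\ \vp\in X(0,5T/8),\ \|\vp\|_{X(0,5T/8)}\leq1\Big\}.$$
It is bounded by $C\|F\|_{L^2}$. Since the fields $\vp$ are divergence free, it vanishes when $F$ is a scalar function times $\Id$.

We first show that the linear system is driven to zero by a symmetric stress, and that this stress only has to be reproduced in the seminorm $\|\cdot\|_*$.

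\begin{Proposition}\label{prop:stress}
There exists $C_0>0$ such that, for every $z^0\in V$, there is $S\in L^2(Q_0;\mathbb S)$ with
$$\|S\|_{L^2(Q_0)}\leq e^{C_0/T}\|z^0\|_V$$
and the following property. For every $F\in C_c^\infty(Q_1;\mathbb S)$, the solution of \eqref{eq:lin} with $G=\nabla\cdot F$ satisfies
\begin{equation}\label{eq:stress}
\|z(T)\|_V\leq CT^{-1}\|F-S\|_*.
\end{equation}
\end{Proposition}

\begin{proof}
For $\vp^1\in V$, let $\vp$ be the solution of \eqref{eq:adj} on $(0,3T/4)$ with $\vp(3T/4)=\vp^1$. We apply Proposition \ref{prop:Carleman} on the interval $(T/4,T/2)$, with $s=s_0$. On the middle half of this interval the corresponding function $\tau$ lies between $1$ and $C/T$. Moreover, $\|\vp(0)\|_{L^2}\leq C\|\vp(t)\|_V$ for all $t$, by Lemma \ref{lem:reg}. Therefore
$$\|\vp(0)\|_{L^2(\Om)}\leq e^{C/T}\|D\vp\|_{L^2(Q_0)}.$$
The linear form $\frac12D\vp|_{Q_0}\mapsto(z^0,\vp(0))$ is thus well defined on a subspace of $L^2(Q_0;\mathbb S)$, with norm at most $e^{C_0/T}\|z^0\|_V$. By the Riesz theorem there is $S\in L^2(Q_0;\mathbb S)$, satisfying the same bound, such that
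$$(z^0,\vp(0))=\iint_{Q_0}S:\nabla\vp\dxt\qquad\mbox{for all }\vp^1\in V.$$
By duality between \eqref{eq:lin} and \eqref{eq:adj},
$$(z(3T/4),\vp^1)=(z^0,\vp(0))-\iint_{Q_1}F:\nabla\vp\dxt=\iint_{Q_1}(S-F):\nabla\vp\dxt.$$
Lemma \ref{lem:reg} gives $\|\vp\|_{X(0,5T/8)}\leq CT^{-1/2}\|\vp^1\|_{L^2}$, and so $\|z(3T/4)\|_{L^2}\leq CT^{-1/2}\|F-S\|_*$. As $G=0$ on $(3T/4,T)$, another application of Lemma \ref{lem:reg} gives \eqref{eq:stress}.
\end{proof}

We now turn to forces parallel to $\be$. To leading order, a force $\be\cos(\lambda\xi\cdot x)$ with $\lambda$ large creates a velocity directed along the projection of $\be$ onto $\xi^\perp$. The next lemma, an analogue of the geometric lemma of \cite{DLS}, says that these directions are enough.

\begin{Lemma}\label{lem:geom}
There exist finitely many unit vectors $\xi_j\in\R^N$, with $\xi_i\neq\pm\xi_j$ for $i\neq j$, numbers $c_j>0$ and linear forms $\Gamma_j$ on $\mathbb S$ such that the vectors $b_j=\be-(\be\cdot\xi_j)\xi_j$ satisfy
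$$\sum_jc_j\,b_j\otimes b_j=\Id,\qquad\sum_j\Gamma_j(S)\,b_j\otimes b_j=S\quad\mbox{for all }S\in\mathbb S.$$
\end{Lemma}

\begin{proof}
Let $\mathcal U$ be the set of unit vectors $\vartheta$ such that $0<\vartheta\cdot\be<1$. It is a nonempty open subset of the sphere, so a quadratic form vanishing on $\mathcal U$ is zero. Hence there are finitely many $\vartheta\in\mathcal U$ for which the matrices $\vartheta\otimes\vartheta$ span $\mathbb S$.

Each such $\vartheta$ belongs to an orthonormal basis of $\R^N$ contained in $\mathcal U$. Indeed, the projection of $\be$ onto $\vartheta^\perp$ is not zero, so $\vartheta^\perp$ has an orthonormal basis whose vectors have positive scalar product with $\be$. None of them equals $\be$, because $\vartheta\cdot\be\neq0$. Each of these bases of $\R^N$ gives a decomposition of $\Id$. Averaging the decompositions and merging repeated vectors, we obtain $\Id=\sum_jc_j'\,\vartheta_j\otimes\vartheta_j$, where $c_j'>0$, the $\vartheta_j\in\mathcal U$ are distinct, and the matrices $\vartheta_j\otimes\vartheta_j$ span $\mathbb S$.

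Let $\xi_j$ be the unit vector in the direction of $\be-(\be\cdot\vartheta_j)\vartheta_j$. Then $b_j=(\be\cdot\vartheta_j)\vartheta_j$ is a positive multiple of $\vartheta_j$, which gives $c_j$ and $\Gamma_j$. If $\xi_i=\pm\xi_j$, then $b_i=b_j$ and so $i=j$.
\end{proof}

\begin{Proposition}\label{prop:waves}
Let $k\geq0$ and $m\geq1$ be integers. There exists $C>0$ with the following property. Let $\mu\geq C/T$, $\eps>0$ and $S\in L^2(Q_0;\mathbb S)$ with $\|S\|_{L^2(Q_0)}\leq\mu\eps$. Then there are $w,r\in C_c^\infty(Q_1)^N$ and $q,v\in C_c^\infty(Q_1)$ such that
\begin{equation}\label{eq:w}
Lw+\nabla q=v\,\be+r,\qquad\nabla\cdot w=0,
\end{equation}
and
\begin{gather}
\|w\otimes w+S\|_*\leq C\mu^{-2}\eps,\label{eq:w1}\\
\|w\|_{C^l}\leq C\mu^{7+22l}\eps^{1/2}\quad(l=0,1,2),\qquad\|v\|_{C^k}\leq C\mu^{51+22k}\eps^{1/2},\label{eq:w2}\\
\|r\|_{C^0}\leq C\mu^{-m}\eps^{1/2}.\label{eq:w3}
\end{gather}
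If $\oy=0$, one can take $r=0$.
\end{Proposition}

\begin{proof}
We use a length, a frequency and an amplitude given by
$$\ell=\mu^{-6},\qquad\lambda=\mu^{22},\qquad A=\mu^7\eps^{1/2},$$
so that $\lambda\ell=\mu^{16}$ and $A^2(\lambda\ell)^{-1}=\mu^{-2}\eps$. Below, $\partial^\alpha$ denotes derivatives in $(x,t)$. Since $\mu\geq C/T$, the closed $3\ell$-neighborhood of $Q_0$ is contained in $Q_1$.

\medskip
\textbf{Step 1.} \emph{The amplitudes.} Let $S_\ell$ be the convolution of $S$ with a standard mollifier in $\R^{N+1}$ supported in the ball of radius $\ell$. As $(N+1)/2\leq2$,
\begin{equation}\label{eq:Sl}
|\partial^\alpha S_\ell|\leq C_\alpha\,\ell^{-2-|\alpha|}\mu\eps=C_\alpha\,\mu^{-1}A^2\ell^{-|\alpha|}.
\end{equation}
Let $\|\vp\|_{X(0,5T/8)}\leq1$. A space translation of length at most $\ell$ changes $\nabla\vp$ by at most $C\ell$ in $L^2(Q_0)$. A time translation by $t'$, with $|t'|\leq\ell$, changes it by at most $C\ell^{1/2}$. Indeed, $u(t)=\vp(t+t')-\vp(t)$ satisfies $\|u\|_V^2\leq\|u\|_{L^2}\|\Delta u\|_{L^2}$, while in $L^2(\Om\times(T/4,T/2))$ the norm of $u$ is at most $\ell$ and that of $\Delta u$ at most $C$. Transferring the convolution to $\nabla\vp$, we get
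\begin{equation}\label{eq:moll}
\|S-S_\ell\|_*\leq C\ell^{1/2}\mu\eps=C\mu^{-2}\eps.
\end{equation}

Choose $\chi\in C_c^\infty(Q_1)$ equal to $1$ on the $\ell$-neighborhood of $Q_0$, with $|\partial^\alpha\chi|\leq C_\alpha\ell^{-|\alpha|}$. By \eqref{eq:Sl}, $A^{-2}|\Gamma_j(S_\ell)|\leq c_j/2$ for large $\mu$. The functions
$$a_j=\sqrt2\,A\,\chi\,\big(c_j-A^{-2}\Gamma_j(S_\ell)\big)^{1/2}$$
therefore belong to $C_c^\infty(Q_1)$. By the chain rule and Lemma \ref{lem:geom},
\begin{equation}\label{eq:a}
|\partial^\alpha a_j|\leq C_\alpha A\,\ell^{-|\alpha|},\qquad\frac12\sum_ja_j^2\,b_j\otimes b_j=A^2\chi^2\,\Id-S_\ell.
\end{equation}

\textbf{Step 2.} \emph{The waves.} For each $j$, put $E_j=\exp(\mathrm i\lambda\xi_j\cdot x)$ and
$$\nabla_j=\mathrm i\xi_j+\lambda^{-1}\nabla,\qquad\Delta_j=\nabla_j\cdot\nabla_j,\qquad\mathcal P_jU=\nabla_j(\nabla_j\cdot U)-\Delta_jU.$$
Given $U\in C_c^\infty(Q_1;\mathbb C^N)$, we define
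\begin{align*}
w_j[U]&=\lambda^{-2}\big(\nabla(\nabla\cdot(E_jU))-\Delta(E_jU)\big)=E_j\,\mathcal P_jU,\\
q_j[U]&=-\lambda^{-2}(\partial_t-\Delta)\nabla\cdot(E_jU).
\end{align*}
The field $w_j[U]$ is divergence free, and a direct computation gives
\begin{equation}\label{eq:conj}
Lw_j[U]+\nabla q_j[U]=\lambda^2E_j\,(U-\mathcal R_jU),
\end{equation}
where
\begin{equation}\label{eq:R}
\mathcal R_jU=\big(1-\Delta_j^2+\lambda^{-2}\partial_t\Delta_j\big)U-\lambda^{-1}(\oy\cdot\nabla_j)\mathcal P_jU-\lambda^{-2}\big((\mathcal P_jU)\cdot\nabla\big)\oy.
\end{equation}
Since $\Delta_j=-1+2\mathrm i\lambda^{-1}\xi_j\cdot\nabla+\lambda^{-2}\Delta$, we can write $\mathcal R_j=\sum_{d=1}^4\lambda^{-d}\mathcal R_{j,d}$. Here $\mathcal R_{j,d}$ is a differential operator in $(x,t)$ of order at most $d$, whose coefficients are smooth on $\overline{Q_1}$ and independent of $\lambda$. By \eqref{eq:a} and induction on $n\geq0$,
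\begin{equation}\label{eq:Rn}
|\partial^\alpha\mathcal R_j^n(a_j\be)|\leq C_{\alpha,n}\,A\,(\lambda\ell)^{-n}\ell^{-|\alpha|}.
\end{equation}

Fix an integer $J$ with $16J\geq51+m$, let $U_j=\sum_{n=0}^{J-1}\mathcal R_j^n(a_j\be)$, and set
\begin{gather*}
w=\operatorname{Re}\sum_jw_j[U_j],\qquad q=\operatorname{Re}\sum_jq_j[U_j],\\
v=\lambda^2\sum_ja_j\cos(\lambda\xi_j\cdot x),\qquad r=-\lambda^2\operatorname{Re}\sum_jE_j\,\mathcal R_j^J(a_j\be).
\end{gather*}
As $U_j-\mathcal R_jU_j=a_j\be-\mathcal R_j^J(a_j\be)$, identity \eqref{eq:conj} gives \eqref{eq:w}. From \eqref{eq:Rn} and $\ell^{-1}\leq\lambda$ we get
$$|\partial^\alpha w|\leq C_\alpha A\lambda^{|\alpha|},\qquad|\partial^\alpha v|\leq C_\alpha A\lambda^{2+|\alpha|},\qquad|\partial^\alpha r|\leq C_\alpha A\lambda^{2+|\alpha|}\mu^{-16J},$$
which imply \eqref{eq:w2} and \eqref{eq:w3}. If $\oy=0$, the operators \eqref{eq:R} are scalar, so $r$ is parallel to $\be$. In that case we replace $(v,r)$ by $(v+r\cdot\be,0)$, and the bounds remain valid.

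\medskip
\textbf{Step 3.} \emph{The stress.} The term of order zero in $\lambda^{-1}$ of $\mathcal P_j$ is the orthogonal projection onto $\xi_j^\perp$. By \eqref{eq:Rn}, we have uniformly in $Q_1$
$$w=\sum_ja_jb_j\cos(\lambda\xi_j\cdot x)+O\big(A(\lambda\ell)^{-1}\big).$$
Expanding the products of cosines and using \eqref{eq:a}, we find
$$w\otimes w+S_\ell=A^2\chi^2\,\Id+\sum_\xi F_\xi\cos(\lambda\xi\cdot x)+O\big(A^2(\lambda\ell)^{-1}\big).$$
Here $\xi$ runs over the vectors $\xi_i+\xi_j$ (all $i,j$) and $\xi_i-\xi_j$ ($i\neq j$), none of which is zero. The coefficients $F_\xi\in C_c^\infty(Q_1;\mathbb S)$ satisfy $|F_\xi|+\ell|\nabla F_\xi|\leq CA^2$. One integration by parts in the direction $\xi$ gives
$$\Big|\iint_{Q_1}\cos(\lambda\xi\cdot x)\,F_\xi:\nabla\vp\dxt\Big|\leq CA^2(\lambda\ell)^{-1}\|\vp\|_{L^2(0,5T/8;H^2)}.$$
Hence $\|w\otimes w+S_\ell\|_*\leq C\mu^{-2}\eps$. With \eqref{eq:moll}, this proves \eqref{eq:w1}.
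\end{proof}

\section{Proof of Theorem \ref{teo:main}}

We combine the two propositions of Section 3 to reduce the distance to the trajectory on one time interval. Throughout this section, $n_k=52+22k$.

\begin{Proposition}\label{prop:step}
Let $k\geq0$ and $m\geq134$ be integers. There exists $C_1\geq1$ with the following property. Let $(t_0,t_0+h)\subset(0,T_0)$ with $0<h\leq1$, let $\mu\geq e^{C_1/h}$, and assume that
\begin{equation}\label{eq:cases}
\mbox{either}\quad\eps=\mu^{-m},\qquad\mbox{or}\quad\oy=0\ \mbox{ and }\ 0<\eps\leq\mu^{-m}.
\end{equation}
Then, for every $z^0\in V$ with $\|z^0\|_V\leq\eps$, there are $v\in C_c^\infty(\om_1\times(t_0,t_0+h))$ and a solution $z\in X(t_0,t_0+h)$ of \eqref{eq:z} with $z(t_0)=z^0$ such that
\begin{equation}\label{eq:onestep}
\|z(t_0+h)\|_V\leq\frac\eps\mu,\qquad\|v\|_{C^k}+\|z\|_{X(t_0,t_0+h)}\leq\mu^{n_k}\eps^{1/2}.
\end{equation}
\end{Proposition}

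\begin{proof}
After a translation we take $t_0=0$. We use Section 3 with $T=h$ and write $X=X(0,h)$. By taking $C_1$ large, we ensure that $\mu\geq e^{C_0/h}$, and that $\mu\geq C/h$ for each of the finitely many constants $C$ that occur below.

Let $S$ be given by Proposition \ref{prop:stress}, so that $\|S\|_{L^2}\leq\mu\eps$. Let $w,q,v,r$ be given by Proposition \ref{prop:waves}. Put $\kappa=\mu^{29}\eps^{1/2}$. Since $\eps^{1/2}\leq\mu^{-67}$, we have $\kappa\leq\mu^{-38}$. In both cases of \eqref{eq:cases},
$$\|w\|_{C^1}\leq C\kappa,\qquad\|r\|_{L^2}\leq C\eps^{3/2}.$$
Let $z_1$ solve \eqref{eq:lin} with initial state $z^0$ and $G=-\nabla\cdot(w\otimes w)$. Lemma \ref{lem:reg} and \eqref{eq:w2} give the first estimate below. The second follows from \eqref{eq:stress} with $F=-w\otimes w$ and from \eqref{eq:w1}:
\begin{equation}\label{eq:z1}
\|z_1\|_X\leq C\mu^{36}\eps\leq\kappa,\qquad\|z_1(h)\|_V\leq Ch^{-1}\mu^{-2}\eps.
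\end{equation}

Set $\mathcal N(u)=(w\cdot\nabla)u+(u\cdot\nabla)w+(u\cdot\nabla)u$. By \eqref{eq:w}, the field $z=w+z_1+z_2$ solves \eqref{eq:z} with $z(0)=z^0$ provided that $z_2\in X$ satisfies
\begin{equation}\label{eq:z2}
Lz_2+\nabla q_2=-r-\mathcal N(z_1+z_2),\qquad z_2(0)=0.
\end{equation}
The embedding $H^2(\Om)\subset L^\infty(\Om)$ gives $\|(u\cdot\nabla)\widetilde u\|_{L^2(\Om\times(0,h))}\leq C\|u\|_X\|\widetilde u\|_X$. Therefore $\mathcal N$ is $C\kappa$-Lipschitz from the ball of radius $2\kappa$ of $X$ into $L^2$, and $\mathcal N(0)=0$.

Consider the map which sends $u\in X$, $\|u\|_X\leq\kappa$, to the solution of \eqref{eq:lin} with zero initial state and $G=-r-\mathcal N(z_1+u)$. By Lemma \ref{lem:reg}, it is $C\kappa$-Lipschitz and its values have norm at most $C(\eps^{3/2}+\kappa^2)\leq\kappa$. For large $\mu$ it is a contraction of this ball, and its fixed point $z_2$ solves \eqref{eq:z2}. From $\|z_2\|_X\leq C\eps^{3/2}+C\kappa(\|z_1\|_X+\|z_2\|_X)$ and \eqref{eq:z1}, we deduce
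$$\|z_2\|_X\leq C\mu^{65}\eps^{3/2}\leq C\mu^{-2}\eps.$$
Since $w(h)=0$, it follows that $\|z(h)\|_V\leq Ch^{-1}\mu^{-2}\eps\leq\eps/\mu$. Finally, by \eqref{eq:w2},
$$\|v\|_{C^k}+\|z\|_X\leq\|v\|_{C^k}+C\|w\|_{C^2}+2\kappa\leq C\mu^{51+22k}\eps^{1/2}\leq\mu^{n_k}\eps^{1/2},$$
which is the second inequality in \eqref{eq:onestep}.
\end{proof}

We can now prove the theorem. We treat together the case $\theta<1/2$ and the case $\theta=1/2$, $\oy=0$. Fix an integer $m\geq\max\{134,\,2n_k+2\}$. If $\theta<1/2$, we also require $n_k/m\leq1/2-\theta$. Let $C_1$ be given by Proposition \ref{prop:step}, and define
$$\rho=1+\frac1m,\qquad h_j=\frac{T}{m+1}\,\rho^{-j},\qquad t_0=0,\qquad t_{j+1}=t_j+h_j\qquad(j\geq0).$$
Then $t_j$ increases to $T$. Let $\eps_0=\|y^0-\oy(0)\|_V$. There is nothing to prove if $\eps_0=0$, so we assume that
\begin{equation}\label{eq:small}
0<\eps_0\leq e^{-mC_1/h_0}=e^{-m(m+1)C_1/T}.
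\end{equation}
We choose
$$\mu_0=\eps_0^{-1/m}\quad\mbox{if }\theta<1/2,\qquad\mu_0=e^{C_1/h_0}\quad\mbox{if }\theta=1/2,$$
and we set
$$\mu_j=\mu_0^{\rho^j},\qquad\eps_j=\eps_0\,(\mu_0/\mu_j)^m.$$
By \eqref{eq:small}, $\mu_0\geq e^{C_1/h_0}$, and hence $\mu_j\geq e^{C_1/h_j}$ for all $j$. The product $\eps_j\mu_j^m=\eps_0\mu_0^m$ equals $1$ in the first case and is at most $1$ in the second. Thus every pair $(\eps_j,\mu_j)$ satisfies \eqref{eq:cases}. Also, $\mu_{j+1}^m=\mu_j^{m+1}$, which means that $\eps_{j+1}=\eps_j/\mu_j$.

Starting from $z(0)=y^0-\oy(0)$, we can therefore apply Proposition \ref{prop:step} successively on the intervals $(t_j,t_{j+1})$. We obtain controls $v_j\in C_c^\infty(\om_1\times(t_j,t_{j+1}))$ and a solution $z\in C([0,T);V)$ of \eqref{eq:z} such that
$$\|z(t_j)\|_V\leq\eps_j,\qquad\|v_j\|_{C^k}+\|z\|_{X(t_j,t_{j+1})}\leq\mu_j^{n_k}\eps_j^{1/2}.$$
Since $\mu_0\geq e$ and $\rho^j\geq1+j/m$, we have $\mu_0/\mu_j\leq e^{-j/m}$. As $m/2-n_k\geq1$,
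\begin{equation}\label{eq:sum}
\sum_{j\geq0}\mu_j^{n_k}\eps_j^{1/2}=\mu_0^{n_k}\eps_0^{1/2}\sum_{j\geq0}\Big(\frac{\mu_0}{\mu_j}\Big)^{m/2-n_k}\leq C\mu_0^{n_k}\eps_0^{1/2}.
\end{equation}
Consequently the series $v=\sum_jv_j$ converges in $C^k(\overline Q)$, the field $z$ belongs to $X(0,T)$, and $z(T)=\lim_jz(t_j)=0$. So $y=\oy+z$ is a strong solution of \eqref{eq:NS} with $y(T)=\oy(T)$.

If $\theta<1/2$, the right-hand side of \eqref{eq:sum} equals $C\eps_0^{1/2-n_k/m}\leq C\eps_0^\theta$. If $\theta=1/2$, it equals $Ce^{n_k(m+1)C_1/T}\eps_0^{1/2}$. In both cases \eqref{eq:cost} holds, and Theorem \ref{teo:main} is proved.\qed

\subsection{Proofs of Corollary \ref{cor:weak} and Proposition \ref{prop:sharp}}

\begin{proof}[Proof of Corollary \ref{cor:weak}]
We may assume $T\leq1$, since once $y$ has reached $\oy$ we can continue it by $\oy$ with $v=0$. We use two classical facts about a bounded Leray--Hopf solution $\oy$ of the unforced system (see \cite[Sections 4 and 5]{Gal}). First, $\oy$ is smooth on $\overline\Om\times(0,T)$. Second, if $y$ is a Leray--Hopf solution of the unforced system starting from $y^0$, then $z=y-\oy$ satisfies the weak--strong stability inequality
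$$\|z(t)\|^2_{L^2}+2\int_0^t\|z\|_V^2\,dt'\leq\|z(0)\|^2_{L^2}+2\|\oy\|_{L^\infty(Q)}\int_0^t\|z\|_{L^2}\|z\|_V\,dt'.$$
Take such a solution $y$. By Gronwall's lemma, $\int_0^{T/2}\|z\|_V^2\,dt\leq C\delta^2$. Hence there is $t_*\in(T/4,T/2)$ such that $y(t_*)\in V$ and $\|z(t_*)\|_V\leq CT^{-1/2}\delta$.

We take $v=0$ up to time $t_*$ and apply Theorem \ref{teo:main} on $(t_*,t_*+T/4)$. The constant in the theorem can be chosen independently of $t_*$, because it depends on $\oy$ only through bounds for finitely many derivatives on $\overline\Om\times[T/4,3T/4]$. The smallness condition therefore holds if $\delta$ is small enough. From time $t_*+T/4$ on, we take $v=0$ and $y=\oy$. The resulting control is continuous, being a uniformly convergent sum of test functions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
As in the counterexample of \cite{LioZua}, we use a Stokes eigenfunction orthogonal to $\be$. Let $a>0$ satisfy $\tan a=a$, and put
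$$\phi(x)=\be\times\nabla\Big(\frac{\sin(a|x|)}{|x|}\Big).$$
This field is smooth, nonzero and divergence free, and it vanishes for $|x|=1$. It satisfies $-\Delta\phi=a^2\phi$ and $\phi\cdot\be=0$. Multiplying \eqref{eq:NS} by $\phi$, we get
$$\frac d{dt}(y,\phi)+a^2(y,\phi)=\int_\Om(y\otimes y):\nabla\phi\,dx.$$
If $y(0)=\delta\phi$ and $y(T)=0$, this identity and the energy inequality give
$$\delta\|\phi\|^2_{L^2}\leq e^{a^2T}\|\nabla\phi\|_{L^\infty}\|y\|^2_{L^2(Q)}\leq C_T\big(\delta^2+\|v\|^2_{L^2(\om\times(0,T))}\big).$$
For small $\delta$, the term $C_T\delta^2$ is absorbed by the left-hand side.
\end{proof}

\end{document}
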